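\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\newcommand{\ov}{\overline}
\newcommand{\e}{\epsilon}
\newcommand{\dg}{\operatorname{div}_\gamma}
\newcommand{\Id}{\operatorname{Id}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defses}{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}
\title[A sharp multiplicity bound for VPMCF]{A sharp multiplicity bound for the Volume Preserving Mean Curvature Flow and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every tangent flow of a Volume Preserving Mean Curvature Flow (VPMCF) of closed embedded surfaces in $\R^3$ is a smooth embedded self-shrinker of Mean Curvature Flow (MCF) with multiplicity at most two. Nothing is assumed about the curvature, the type of the singularity or the nonlocal term. The bound is attained, so this is the sharp counterpart of the multiplicity one theorem of Bamler and Kleiner. We also show that only the nonlocal term can produce a double sheet, and we reduce the singularities of embedded spheres to six models.
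\end{abstract}
\maketitle

\section{Introduction}

Which singularities can the Volume Preserving Mean Curvature Flow (VPMCF) form? Lambert and M\"ader-Baumdicker \cite{LM} showed that the nonlocal term is square integrable on finite time intervals and therefore disappears under blowup. In particular, type I singularities are modelled on self-shrinkers of Mean Curvature Flow (MCF). This leaves open how many sheets of the flow may collapse onto the same shrinker. For MCF of embedded surfaces, Ilmanen \cite{Ilm} conjectured that the answer is one, and this was proved by Bamler and Kleiner \cite{BK}. We show that for VPMCF the answer is two.

A family of closed surfaces $X:M^2\times[0,T)\to\R^3$ moves by VPMCF if
\[
\frac{dX}{dt}=-(H-\ov H)\nu,\qquad \ov H=\frac1{|M_t|}\int_{M_t}H\,d\mu .
\]
We take $T<\infty$ and assume that $M_t=\partial\Omega_t$ is embedded for $t<T$, with outer normal $\nu$. The case of interest is that $T$ is the first singular time of the regions $\Omega_t$, at which either the curvature blows up or the boundary touches itself.

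The flow goes back to Gage \cite{Gage} and Huisken \cite{Hu87}, who proved that convex solutions become round. Without convexity it behaves rather differently from MCF. It can lose mean convexity \cite{CRM}, and it can drive an embedded surface into itself while staying smooth \cite{MS}. Singularities have been studied under axial symmetry in \cite{AK} and for general immersions in \cite{LM}. For flows with a bounded additional force, Sun \cite{Sun18} extended Ilmanen's theorem that tangent flows have smooth support, but this gives no control of the multiplicity. For the regularity of weak solutions at large times see \cite{AJJ}.

For MCF itself, multiplicity one was known before \cite{BK} for mean convex flows by White \cite{Wh}, and under a type I bound on $H$ by Li and Wang \cite{LW}. Further proofs have appeared recently, see \cite{New1} and \cite[Appendix A]{New2}. The argument of \cite{BK} rests on a differential inequality for the distance between neighbouring sheets. Under VPMCF the evolution of this distance contains the source term $\pm2\ov H$. After rescaling, this term tends to zero, but so does the distance, and the term cannot be treated as an error. We will instead compare sheets with the \emph{same} orientation, for which it cancels. The sheet between them may be arbitrarily close to one of its neighbours and joined to it by necks, so we need a way of cutting out necks which does not refer to their size or position.

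The paper is arranged as follows. In Section \ref{sec:tangent} we construct tangent flows without a type I hypothesis. In Section \ref{sec:gauss} we cut out the necks, using a logarithmic cutoff on the Gauss sphere. In Section \ref{sec:gap} we derive a limiting inequality for the distance between two sheets. Section \ref{sec:main} contains the main result:
\begin{center}
\emph{Every tangent flow of an embedded VPMCF in $\R^3$ is a smooth embedded\\ self-shrinker of MCF with multiplicity one or two.}
\end{center}
We also identify the mechanism behind the second case:
\begin{center}
\emph{Multiplicity two occurs only if $\ov H$ pushes the sheets together at times arbitrarily\\ close to $T$, and the typical distance between them is bounded by the size of this push.}
\end{center}
Together with Brendle's classification \cite{Br} this gives:
\begin{center}
\emph{Every tangent flow of a VPMCF of embedded spheres is a plane,\\ a round sphere or a round cylinder, taken once or twice.}
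\end{center}
The proofs apply to every forcing term in $L^2(0,T)$. They do not use \cite{BK}, and for zero forcing they recover its conclusion for tangent flows at the first singular time. In Appendix \ref{app} we give a VPMCF whose tangent flow is a double sphere. It shows that both the bound on the multiplicity and the bound on the distance are optimal.

\section{Notation}

Throughout, $T<\infty$ and $\Omega_t\subset\R^3$, $t\in[0,T)$, are bounded open sets whose boundaries $M_t$ form a smooth family of closed embedded surfaces, not necessarily connected. We write $g$ for the sum of the genera of the components, $\nu$ for the outer normal, $A=d\nu$ and $H=\operatorname{tr}A$. We assume that
\begin{equation}\label{eq:flow}
\ip{\partial_tX}{\nu}=h(t)-H,\qquad\int_0^Th^2\,dt<\infty .
\end{equation}
By \cite[Corollary 8]{LM}, a closed VPMCF with nonzero enclosed volume satisfies $\int_0^t\ov H^2\le C(1+t^2)e^{c\sqrt t}$. \emph{Hence every embedded VPMCF satisfies \eqref{eq:flow} with $h=\ov H$.}

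We fix a point $x_0$ which is reached at time $T$, that is, a limit of points $x_i\in M_{t_i}$ with $t_i\to T$. The rescaled flow is
\[
s=-\log(T-t),\qquad O_s=e^{s/2}(\Omega_t-x_0),\qquad N_s=\partial O_s .
\]
Its normal speed is
\[
V=k-S,\qquad\text{where}\qquad S=H-\tfrac12\ip x\nu,\qquad k(s)=e^{-s/2}h(t),
\]
and $\int k^2ds=\int h^2dt<\infty$. On any surface, $\mu$ is the area measure, $d\gamma=(4\pi)^{-1}e^{-|x|^2/4}d\mu$, and $\dg$ is the divergence with respect to $\gamma$. The first variation of Gaussian area under a normal speed $V$ is $\int VS\,d\gamma$.

A \emph{shrinker} is a connected, smooth, properly embedded surface $\Sigma$ without boundary on which $S=0$. It divides $\R^3$ into two components, and we write $n$ for a unit normal. Finally, $a_+=\max(a,0)$ and $a_-=\max(-a,0)$.

\section{Monotonicity and tangent flows}\label{sec:tangent}

\begin{lemma}\label{lem:basic}
The rescaled flow has the following properties.
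\begin{enumerate}[label=\alph*)]
\item There is a $D$ such that $|N_s\cap B_r(x)|\le Dr^2$ for all $s,x,r$.
\item $\gamma(N_s)$ converges to some $\Theta>0$, and $\int^\infty\int_{N_s}(S^2+V^2)\,d\gamma\,ds<\infty$.
\item $\int_{N_s\cap B_R}|A|^2d\mu\le C_R\big(1+\int_{N_s}S^2d\gamma\big)$ for all $s$ and $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{eq:mono}
\frac d{ds}\gamma(N_s)=\int_{N_s}(k-S)S\,d\gamma\le\frac{k^2}2\gamma(N_s)-\frac12\int_{N_s}S^2d\gamma .
\end{equation}
Let $\psi(t)=\exp(-\frac12\int_0^th^2)\ge\psi(T)>0$, and let $\Phi_{(x,t_0)}$ be the two-dimensional backward heat kernel. The same computation about the centre $(x,t_0)$ shows that $\psi(t)\int_{M_t}\Phi_{(x,t_0)}$ is nonincreasing. This is the version of Huisken's formula \cite{Hu90} in \cite[Proposition 9]{LM}. As $\int_{M_0}\Phi_{(x,t_0)}$ is bounded independently of the centre, the choice $t_0=t+r^2$ gives a). We also obtain
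\begin{equation}\label{eq:lower}
\int_{M_t}\Phi_{(x,t_0)}\,d\mu\ge\psi(T)\qquad\text{if }x\in M_{t_0}\text{ and }t<t_0<T.
\end{equation}
By continuity this holds for the centre $(x_0,T)$, and b) follows from \eqref{eq:mono}. Part c) follows from Ilmanen's local Gauss--Bonnet estimate \cite[Theorem 3]{Ilm}: a surface $N$ of genus $g$ satisfying a) has
\[
\int_{N\cap B_R}|A|^2d\mu\le C\Big(\int_{N\cap B_{2R}}H^2d\mu+g+D\Big).\qedhere
\]
\end{proof}

We quote two compactness results.

\begin{theorem}[Ilmanen; Colding--Minicozzi]\label{thm:cpt}
Consider a sequence of properly embedded surfaces in $\R^3$ without boundary, with uniformly bounded genus and area ratios.
\begin{enumerate}[label=\alph*)]
\item If $\int S^2d\gamma\to0$, then every nonzero varifold limit has the form $m\Sigma$, with $\Sigma$ a shrinker and $m\in\mathbb N$.
\item If the surfaces are shrinkers, then a subsequence converges to a shrinker, locally smoothly and with multiplicity one.
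\end{enumerate}
\end{theorem}

Part a) is what the proofs of \cite[Theorems 1 and 2]{Ilm} establish for a sequence of time slices, and it involves no flow; compare \cite{Sun19}. Indeed, the limit is smoothly immersed away from the locally finite set where $|A|^2$ concentrates (see also \cite[Theorem 1.10]{BN}). Its local sheets cannot cross, so by the maximum principle its support is embedded there, and the remaining points are removable. The support is connected by the Frankel property of shrinkers \cite[Appendix C]{CCMS}, and the multiplicity is then constant. Part b) is the main theorem of \cite{CMc}, whose proof places no restriction on the number of ends.

\begin{proposition}\label{prop:tangent}
Every sequence $s_j\to\infty$ has a subsequence for which there are a shrinker $\Sigma$ and $m\in\mathbb N$ such that $N_{s_j+s}\to m\Sigma$ as measures, locally uniformly in $s\in\R$, and as varifolds for almost every $s$. Every limit of points $x_j\in N_{s_j+\tau_j}$ with $\tau_j$ bounded lies on $\Sigma$.
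\end{proposition}

\begin{proof}
For $\varphi\in C^1_c(\R^3)$ we have $\frac d{ds}\int_{N_s}\varphi\,d\gamma=\int_{N_s}V(\partial_\nu\varphi+S\varphi)\,d\gamma$. By Lemma \ref{lem:basic}, the area measures of $N_{s_j+s}$ therefore subconverge, locally uniformly in $s$, to a measure which does not depend on $s$ and has Gaussian mass $\Theta$. Along a further subsequence, $\int_{N_{s_j+s}}S^2d\gamma\to0$ for almost every $s$. For these $s$, Theorem \ref{thm:cpt}a) identifies every varifold limit with the same $m\Sigma$.

If $x_j\to x$ as in the statement, then rescaling \eqref{eq:lower} and passing to the limit gives
\[
\frac m{4\pi\tau}\int_{\sqrt{1+\tau}\,\Sigma}e^{-|y-x|^2/4\tau}d\mu(y)\ge\psi(T)\qquad\text{for all }\tau>0 .
\]
Letting $\tau\to0$ shows that $x\in\Sigma$.
\end{proof}

\begin{defses}
We call such a subsequence a \emph{blowup sequence} with limit $m\Sigma$. The MCF $\sqrt{-t}\,\Sigma$, $t<0$, taken with \emph{multiplicity} $m$, is a \emph{tangent flow} at $(x_0,T)$.
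\end{defses}

\section{The Gauss map and decomposition into sheets}\label{sec:gauss}

Fix a blowup sequence with limit $m\Sigma$, a bounded open interval $I$, and a connected, relatively compact open set $K\subset\Sigma$ with smooth (possibly empty) boundary. For small $\delta$ we use the coordinates $x=y+zn(y)$ on the tube $\{y\in K,\ |z|<\delta\}$. We put $\Pi(x)=y$ and extend $n$ as $n\circ\Pi$. Let $\Gamma_s$ be the part of $N_{s_j+s}$ in the tube, and let
\[
c=\ip\nu n .
\]
We often omit the index $j$, and we write $\iint_\Gamma$ for $\int_I\int_{\Gamma_s}d\mu\,ds$. Constants may depend on $K$ and $I$, but not on $j$. By Section \ref{sec:tangent},
\begin{equation}\label{eq:facts}
\sup_\Gamma|z|\to0,\qquad|\Gamma_s|\to m|K|,\qquad\iint_\Gamma(1-c^2+S^2+V^2)\to0,\qquad\iint_\Gamma|A|^2\le C .
\end{equation}
In particular, $(x,s)\mapsto(\Pi(x),s)$ is a proper map to $K\times I$ for large $j$. Since $H-S$ is bounded, \eqref{eq:facts} and the Cauchy--Schwarz inequality give
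\begin{equation}\label{eq:steep}
\iint_{\Gamma\cap\{|c|\le c_0\}}(1+|A|+H^2)\to0\qquad\text{for every }c_0<1 .
\end{equation}

\subsection{Distribution of curvature}
Because of necks, we cannot add $|A|^2$ to the integrand in \eqref{eq:steep}. However, the curvature of the necks is spread evenly over the Gauss sphere. The next lemma is a local form of the constancy of the degree of the Gauss map.

\begin{lemma}\label{lem:gauss}
There is a constant $C$ such that for all nonnegative $f\in C_c^\infty(-1,1)$,
\[
\limsup_{j\to\infty}\iint_\Gamma f(c)|A|^2\le C\int_{-1}^1f .
\]
\end{lemma}

\begin{proof}
The tensor $\hat A=H\Id-A$ is divergence free by the Codazzi equations, and $\hat AA=(\det A)\Id$. With $n^\top=n-c\nu$ we have
\begin{equation}\label{eq:gradc}
\nabla c=An^\top+O(1),\qquad\nabla n^\top=-cA+O(1),\qquad|n^\top|^2=1-c^2 .
\end{equation}
For $P\in C_c^\infty(-1,1)$ it follows that
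\[
\operatorname{div}\big(P(c)\hat An^\top\big)=\big((1-c^2)P\big)'\det A+O\big((|P|+|P'|)|A|\big).
\]
We work over a slightly larger domain than $K$, where \eqref{eq:facts} and \eqref{eq:steep} still hold. Let $\eta\geq0$ be a cutoff function of $y$, compactly supported in this domain and equal to one on $K$. Every $f_1\in C_c^\infty(-1,1)$ with integral zero can be written as $((1-c^2)P)'$. Integrating by parts and using \eqref{eq:steep}, we get $\iint\eta f_1(c)\det A\to0$.

Fix $f_0\in C_c^\infty(-1,1)$ with integral one and take $f_1=f-(\int f)f_0$. Since $|A|^2=H^2-2\det A$, another use of \eqref{eq:steep} gives
\[
\iint\eta f(c)|A|^2=-2\Big(\int f\Big)\iint\eta f_0(c)\det A+o(1).
\]
The last double integral is bounded by \eqref{eq:facts} and does not involve $f$.
\end{proof}

\subsection{Cutting out the necks}
The following says that the necks have vanishing parabolic capacity. That necks should be negligible for the separation of sheets is an insight of \cite{BK}.

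\begin{proposition}\label{prop:sheets}
After passing to a subsequence, there are numbers $\e_j\to0$, sets $G_j\subset U_j\subset K\times I$ with $U_j$ open, smooth functions $u_1<\dots<u_m$ on $U_j$, and smooth functions $\zeta:K\times I\to[0,1]$ with the following properties.
\begin{enumerate}[label=\alph*)]
\item The graph of $u_a(\cdot,s)$ lies in $\Gamma_s$, and $|u_a|+|\nabla u_a|\le\e_j$. On this graph $c$ has a fixed sign $\sigma_a$, and $\sigma_{a+1}=-\sigma_a$.
\item Over $G_j$, $\Gamma$ consists exactly of these graphs. The measure of $(K\times I)\setminus G_j$ tends to zero, and so does that of the part of $\Gamma$ over it.
\item $\zeta=1$ on $G_j$ and $\partial_s\zeta=\dg Y+E$, where $\zeta,Y,E$ are smooth, their supports relative to $K\times I$ lie in $U_j$, and
\[
\|\nabla\zeta\|_{L^2(K\times I)}+\|Y\|_{L^2(K\times I)}+\|E\|_{L^1(K\times I)}\to0 .
\]
\end{enumerate}
\end{proposition}

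\begin{proof}
In this proof, $\sum$ denotes summation over the fibre $\Gamma_s\cap\Pi^{-1}(y)$. The Jacobian of $\Pi$ on $\Gamma_s$ is $|c|(1+O(|z|))$, so $\int_{K\times I}\sum\varphi\le2\iint_\Gamma\varphi$ for $\varphi\ge0$.

\underline{Step 1}: Counting sheets. Let $\phi:[-1,1]\to[0,1]$ be smooth, zero for $|c|\le\frac13$ and one for $|c|\ge\frac23$. The function $Q=\sum\phi(c)$ is smooth on $K\times I$. By \eqref{eq:steep} and \eqref{eq:gradc}, $\nabla Q\to0$ in $L^1$, and $Q$ differs from the cardinality of the fibre by $o(1)$ in $L^1$. By \eqref{eq:facts}, the average of $Q$ over $K$ tends to $m$ in $L^1(I)$. The Poincar\'e inequality on $K$ now shows that the fibre has exactly $m$ points outside a set of measure $o(1)$.

The connected set $\{z=-\delta/2\}$ does not meet $\Gamma_s$ for any $s\in I$. We put $\sigma_1=1$ if it lies in $O_{s_j+s}$ and $\sigma_1=-1$ otherwise, and we pass to a subsequence on which this sign is fixed. On a fibre whose points are all transversal, the signs of $c$ alternate, starting with $\sigma_1$.

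\underline{Step 2}: The cutoff function. Fix $\beta_0\in C_c^\infty(1,3)$ with $\beta_0(2)=1$. For the moment also fix $L\ge1$, and put
\[
\beta(c)=\beta_0\big(L^{-1}|\operatorname{artanh}c|\big),\qquad\mathcal B=\sum\beta(c)^2 .
\]
Then $\mathcal B$ is smooth on $K\times I$. Call a point of $\Gamma$ \emph{flat} if $|c|>\tanh2L$. Over the open set $\{\mathcal B<1\}$ there is no point with $|c|=\tanh2L$. Over this set the projection of the flat points is therefore a proper local diffeomorphism, hence a finite covering. By embeddedness its sheets are ordered by height, so over each component they are graphs.

Let $U_j$ be the union of the components over which there are exactly $m$ such graphs, with signs $\sigma_a=(-1)^{a-1}\sigma_1$. These graphs define the $u_a$, and $|\nabla u_a|\le Ce^{-2L}$. Let $G_j$ be the set over which the fibre has exactly $m$ points, all with $|c|>\tanh3L$. Then $G_j\subset U_j$ and $\mathcal B=0$ on $G_j$. By Step 1 and \eqref{eq:steep}, the complement of $G_j$ has measure $o(1)$. The part of $\Gamma$ over $G_j$ has measure at least $m|K||I|-o(1)$, so b) follows from \eqref{eq:facts}.

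Let $\chi:\R\to[0,1]$ be smooth with $\chi(0)=1$ and $\chi=0$ on $[\frac12,\infty)$. We define $\zeta=\chi(\mathcal B)$ on $U_j$ and $\zeta=0$ elsewhere. This is smooth because $\mathcal B=1$ on the relative boundary of $U_j$.

\underline{Step 3}: The spatial derivative. By Cauchy--Schwarz and \eqref{eq:gradc},
\[
|\nabla\mathcal B|^2\le C\,\mathcal B\sum\beta'(c)^2\big((1-c^2)|A|^2+1\big)
\]
with $C$ independent of $L$. Lemma \ref{lem:gauss}, \eqref{eq:steep} and the substitution $c=\tanh\vartheta$ give
\begin{equation}\label{eq:cap}
\limsup_{j\to\infty}\int_{\{\mathcal B\le1\}}|\nabla\mathcal B|^2\le C\int_{-1}^1(1-c^2)\beta'(c)^2dc=\frac{2C}L\int(\beta_0')^2 .
\end{equation}

\underline{Step 4}: The time derivative. Near a point where $c\in\operatorname{spt}\beta$, the flow is the graph of a function $u$ with $|\nabla u|\le C$, $|\nabla^2u|\le C(1+|A|)$ and $|\partial_su|\le C|V|$. There $\beta(c)=\tilde\beta(y,u,\nabla u)$ for a smooth function $\tilde\beta(y,z,p)$, and
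\[
\partial_s\tilde\beta^2=\dg\big(2\tilde\beta\tilde\beta_p\,\partial_su\big)+\big(2\tilde\beta\tilde\beta_z-\dg(2\tilde\beta\tilde\beta_p)\big)\partial_su .
\]
Summing over the fibre, we find $\partial_s\mathcal B=\dg Y_0+E_0$ with
\[
|Y_0|^2\le C_L\,\mathcal B\sum V^2,\qquad|E_0|\le C_L\sum|V|(1+|A|).
\]
On $U_j$ put $Y=\chi'(\mathcal B)Y_0$ and $E=\chi'(\mathcal B)E_0-\chi''(\mathcal B)\ip{\nabla\mathcal B}{Y_0}$, and extend both by zero. For fixed $L$, \eqref{eq:facts} and \eqref{eq:cap} show that $Y\to0$ in $L^2$ and $E\to0$ in $L^1$.

The proposition follows on letting $L=L_j$ tend to infinity sufficiently slowly.
\end{proof}

\begin{remark}\label{rem:global}
By b), the heights $u_a$ obtained from different choices of $K$ and $I$ agree on the common domain outside a set of measure $o(1)$. After a diagonal argument we may regard them as functions on $\Sigma\times\R$, defined outside sets which tend to zero locally in measure. Bounded expressions in the $u_a$ are set to zero where they are undefined. From now on we pass to such a subsequence of every blowup sequence.
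\end{remark}

The use of Theorem \ref{thm:cpt}b) in the next proof follows Bernstein and Wang \cite{BW}.

\begin{cor}\label{cor:const}
Every limit $m\Sigma$ at $(x_0,T)$ has $\operatorname{genus}(\Sigma)\le g$, and $m$ does not depend on the blowup sequence. If $m=2$, then as $s\to\infty$ either $O_s\to\emptyset$ or $O_s\to\R^3$ in $L^1_{\rm loc}$.
\end{cor}

\begin{proof}
Take $2g'$ simple closed curves in $\Sigma$ with nondegenerate intersection matrix modulo two, and let $K$ contain them. By Fubini's theorem, for large $j$ there are a time $s$ and a nearby parallel copy of each curve on which $\zeta(\cdot,s)>0$. The graph of $u_1$ embeds a neighbourhood of these copies into $N_{s_j+s}$. Hence $g'\le g$.

The limit set of the precompact continuous curve of measures $s\mapsto\mu_{N_s}$ is connected. Suppose that $m_i\Sigma_i\to m\Sigma$ within this set. The $m_i$ are bounded by Lemma \ref{lem:basic}a). By Theorem \ref{thm:cpt}b), every subsequence of the $\Sigma_i$ subconverges with multiplicity one, so $m_i=m$ for large $i$. Thus the multiplicity is continuous on the limit set, and so constant.

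Let $m=2$. By Proposition \ref{prop:tangent}, for large $j$ a compact connected subset of $\R^3\setminus\Sigma$ lies either inside $O_{s_j+s}$ for all $s\in I$, or outside for all $s\in I$. Fibres over $G_j$ have two transversal points, so the same alternative holds on both sides of $\Sigma$. Hence the only limit points of $O_s$ are $\emptyset$ and $\R^3$. As the volume of $O_s\cap B_1$ is continuous in $s$, only one of them occurs.
\end{proof}

\section{Evolution of the distance between sheets}\label{sec:gap}

In this section we assume that $m\ge2$.

\begin{defses}\label{def:kappa}
If $m=2$, we put $\sigma=1$ when $O_s\to\emptyset$ and $\sigma=-1$ when $O_s\to\R^3$, so that $\sigma_2=\sigma$. We define
\[
\kappa(s)=\sup_{s'\ge s}\int_{s'}^{s'+1}(\sigma k)_-\,d\tau ,
\]
and we call the pair $(1,2)$ \emph{admissible}. If $m\ge3$, we put $\kappa\equiv0$ and call the pairs $(a,a+2)$, $1\le a\le m-2$, admissible.
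\end{defses}

Thus $\kappa$ measures how strongly the forcing pushes an admissible pair of sheets together. It is nonincreasing and tends to zero.

A normalised difference of heights is expected to satisfy the linearised equation, as in \cite{CMc,LW}. Our cutoff function can only be paired with bounded quantities, so we pass to the limit in a bounded concave function of this difference.

\begin{proposition}\label{prop:kpp}
Let $s_j$ be a blowup sequence, and let $r_j>0$ satisfy $\kappa(s_j)/r_j\to0$. For an admissible pair $(a,b)$ put
\[
w=u_b-u_a,\qquad v_j=\frac w{w+r_j}.
\]
Then a subsequence of $v_j$ converges locally in measure on $\Sigma\times(0,\infty)$ to a function $v$ with $0\le v\le1$ and $\nabla v\in L^2_{\rm loc}$, which satisfies
\begin{equation}\label{eq:kpp}
\partial_sv\ge\dg\nabla v+|\nabla v|^2+\tfrac12v(1-v)
\end{equation}
in the sense of distributions.
\end{proposition}

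\begin{proof}
By Remark \ref{rem:global} it suffices to work on $K\times I$ with $I\subset(0,\infty)$. We write $e_j$ for any nonnegative function on $U_j$ whose $L^2$ norm tends to zero. It may change from line to line.

\underline{Step 1}: The equation for $w$. The Gaussian area of a normal graph is $\int F(y,u,\nabla u)\,d\gamma$, where $F=JW$ and
\[
J=\det(\Id+zA_\Sigma)\,e^{-\frac z2\ip yn-\frac{z^2}4},\qquad W=\sqrt{1+|(\Id+zA_\Sigma)^{-1}p|^2}.
\]
Put $\omega=W/J$ and $q=|A_\Sigma|^2+\frac12$. As $\Sigma$ is a shrinker, we have the Taylor expansions
\begin{equation}\label{eq:taylor}
F=1+\tfrac12|p|^2-\tfrac12qz^2+O(|z|^3+|p|^3),\qquad\omega=1+O(z^2+|p|^2).
\end{equation}
A superscript $a$ will denote evaluation on the $a$-th sheet. The first variation formula gives
\[
\mathcal E^a:=\dg F_p^a-F_z^a=-\sigma_aJ^aS^a,\qquad\text{so}\qquad\partial_su_a=\sigma_aW^aV^a=\omega^a\mathcal E^a+\sigma_akW^a .
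\]
Subtracting the equations for $u_a$ and $u_b$, we obtain
\begin{equation}\label{eq:w}
\partial_sw=\dg P+qw+R+(\sigma_b-\sigma_a)kW^a,
\end{equation}
where $P=\omega^a(F_p^b-F_p^a)$ and
\[
R=-\ip{\nabla\omega^a}{F_p^b-F_p^a}-\big[\omega^a(F_z^b-F_z^a)+qw\big]+(\omega^b-\omega^a)\mathcal E^b+\sigma_bk(W^b-W^a).
\]
By \eqref{eq:taylor}, $|\nabla\omega^a|\le C\e_j(1+|A^a|)$, and the mean value theorem gives
\begin{align*}
|P-\nabla w|&\le C\e_j(w+|\nabla w|),\\
|R|&\le C\big(\e_j(1+|A^a|)+|S^b|+|k|\big)(w+|\nabla w|)\le e_j(w+|\nabla w|).
\end{align*}
If $m\ge3$, the last term of \eqref{eq:w} vanishes. If $m=2$, it is at least $-4(\sigma k)_-$. By our hypothesis, in both cases it is at least $-r_je_j^2$.

\underline{Step 2}: The inequality for $v_j$. We have $v_j=\varphi(w)$ with $\varphi(w)=w/(w+r_j)$, and
\[
0<\varphi'\le r_j^{-1},\qquad w\varphi'=v_j(1-v_j),\qquad w^2|\varphi''|\le2,\qquad-\varphi''\ge2(\varphi')^2 .
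\]
It follows that
\[
-\varphi''\ip{\nabla w}P\ge(2-C\e_j)|\nabla v_j|^2-C\e_j,\qquad|\varphi'R|\le e_j(1+|\nabla v_j|).
\]
The field $Z=\varphi'P$ satisfies $|Z-\nabla v_j|\le C\e_j(1+|\nabla v_j|)$. Multiplying \eqref{eq:w} by $\varphi'$ and using $q\ge\frac12$, we get for large $j$
\[
\partial_sv_j\ge\dg Z+\tfrac32|\nabla v_j|^2+\tfrac12v_j(1-v_j)-e_j^2\qquad\text{on }U_j .
\]

\underline{Step 3}: Extension across the necks. Put $\tilde v_j=\zeta^2v_j$ and $\tilde Z=\zeta^2Z+2\zeta v_jY$. Extended by zero, these are smooth on $K\times I$, and
\[
\partial_s\tilde v_j-\dg\tilde Z=\zeta^2(\partial_sv_j-\dg Z)-2\zeta\ip{\nabla\zeta}Z-2\ip{\nabla(\zeta v_j)}Y+2\zeta v_jE .
\]
By Proposition \ref{prop:sheets}c) and Young's inequality, the last three terms together are at least $-\frac14\zeta^2|\nabla v_j|^2-e_j^2$. Moreover, $|\nabla\tilde v_j|^2\le\frac98\zeta^2|\nabla v_j|^2+e_j^2$, and $\zeta=1$ outside a set of measure $o(1)$. Hence on all of $K\times I$,
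\begin{gather}
\partial_s\tilde v_j-\dg\tilde Z+e_j^2\ge|\nabla\tilde v_j|^2+\tfrac18\zeta^2|\nabla v_j|^2+\tfrac12\tilde v_j(1-\tilde v_j),\label{eq:approx}\\
|\tilde Z-\nabla\tilde v_j|\le C\e_j\zeta|\nabla v_j|+e_j .\notag
\end{gather}

\underline{Step 4}: The limit. Test \eqref{eq:approx} with $\eta^2$, where $\eta\in C_c^\infty(K\times I)$. As $0\le\tilde v_j\le1$, Young's inequality shows that $\nabla\tilde v_j$ and $\zeta\nabla v_j$ are bounded in $L^2_{\rm loc}$. Thus $\tilde Z-\nabla\tilde v_j\to0$ in $L^2_{\rm loc}$. The left hand side of \eqref{eq:approx} is nonnegative, so the same test bounds it in $L^1_{\rm loc}$.

Locally, then, $\tilde v_j$ is bounded in $L^2_sH^1_y$ and $\partial_s\tilde v_j$ is bounded in $L^1_sH^{-2}_y$. By the Aubin--Lions--Simon lemma \cite[Corollary 4]{Si}, these bounds imply that a subsequence converges in $L^2_{\rm loc}$. We pass to the limit in \eqref{eq:approx}, using weak lower semicontinuity for $|\nabla\tilde v_j|^2$.
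\end{proof}

\begin{lemma}\label{lem:spread}
If the function $v$ above is not zero almost everywhere, then
\[
\int_l^{l+1}\int_\Sigma(1-v)\,d\gamma\,ds\to0\qquad\text{as }l\to\infty .
\]
\end{lemma}

\begin{proof}
As $\gamma(\Sigma)<\infty$, there are spatial cutoff functions $\eta\nearrow1$ with $\int|\nabla\eta|^2d\gamma\to0$. We test \eqref{eq:kpp} with $\eta^2$ and use $2\eta|\nabla\eta||\nabla v|\le\frac12\eta^2|\nabla v|^2+2|\nabla\eta|^2$. In the limit,
\[
\frac d{ds}\int_\Sigma v\,d\gamma\ge\frac12\int_\Sigma\big(|\nabla v|^2+v(1-v)\big)d\gamma
\]
as distributions. So, outside a null set of times, $\int v\,d\gamma$ is nondecreasing, and it has a positive limit. Since it is bounded, the right hand side tends to zero along some sequence of such times going to infinity. As $\Sigma$ is connected, the local Poincar\'e inequality shows that $v$ subconverges along this sequence to a constant, which must be $0$ or $1$. The value $0$ is excluded, so $\int v\,d\gamma\to\gamma(\Sigma)$.
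\end{proof}

\section{Multiplicity of finite time singularities}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $M_t\subset\R^3$, $t\in[0,T)$, $T<\infty$, be a VPMCF of closed embedded surfaces of genus $g$, or more generally an embedded solution of \eqref{eq:flow}. Let $x_0$ be reached at time $T$. Then every tangent flow at $(x_0,T)$ is given by a smooth, connected, properly embedded shrinker of genus at most $g$, with multiplicity
\[
m\in\{1,2\}.
\]
The multiplicity is the same for all tangent flows at $(x_0,T)$.
\end{theorem}

To describe the double case, we measure the distance from $x\in N_s$ to the opposite sheet by
\[
d(x,s)=\inf\{|x-x'|:x'\in N_s,\ \ip{\nu(x)}{\nu(x')}<0\}.
\]

\begin{theorem}\label{thm:double}
Suppose that $m=2$ in Theorem \ref{thm:main}, and let $\sigma,\kappa$ be as in Definition \ref{def:kappa}.
\begin{enumerate}[label=\alph*)]
\item There are times $t$ arbitrarily close to $T$ with $\sigma h(t)<0$.
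\item For every $\e>0$ there is a $C$ such that for all sufficiently large $s$,
\[
\int_s^{s+1}\gamma\big(\{x\in N_\tau:d(x,\tau)>C\kappa(s)\}\big)\,d\tau\le\e .
\]
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:rate}
If $h\equiv0$, then a) forces $m=1$. If $h$ is bounded, then $\kappa(s)\le Ce^{-s/2}$, and b) says that in the original variables the typical distance between the sheets is $O(T-t)$.
\end{remark}

\begin{cor}\label{cor:models}
For an embedded VPMCF in $\R^3$ the following hold.
\begin{enumerate}[label=\alph*)]
\item If $M_0$ has genus zero, every tangent flow is a plane, a round sphere or a round cylinder, with multiplicity one or two.
\item If $H$ is bounded below on $[0,T)$, every tangent flow is a plane, a round sphere or a round cylinder with multiplicity one, or a plane with multiplicity two.
\item If $\ov H\ge0$ near $T$ and $m=2$, then $O_s\to\R^3$. That is, only a layer of the complement of $\Omega_t$ can collapse.
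\end{enumerate}
\end{cor}

\begin{proof}[Proof of Corollary \ref{cor:models}]
Planes, round spheres and round cylinders are the only properly embedded shrinkers of genus zero \cite{Br}, which gives a). Part c) is Theorem \ref{thm:double}a).

In case b) we have $\frac12\ip x\nu\ge-S-Ce^{-s/2}$ on $N_s$. Passing to the limit on each sheet gives $\sigma_a\ip yn\ge0$ on $\Sigma$. If $m=2$, then $\ip yn=0$, so $\Sigma$ is a smooth cone and hence a plane. If $m=1$, then $\Sigma$ is a mean convex embedded shrinker with polynomial area growth. Such a shrinker is a plane, a round sphere or a round cylinder \cite{Hu90,CMg}.
\end{proof}

For the proof of the theorems we assume that $m\ge2$. By Corollary \ref{cor:const}, $\theta:=\Theta/m$ equals $\gamma(\Sigma)$ for every limit $m\Sigma$. As $\Sigma$ may depend on the blowup sequence, we need a measure of separation which does not refer to it.

\begin{defses}
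The \emph{averaged density} and the \emph{separation scale} are
\begin{gather*}
\mathcal D(s,r)=\frac2{\pi r^2}\int_s^{s+1}\int_{N_\tau}\int_{N_\tau}\Big(1-\frac{|x-x'|^2}{r^2}\Big)_+d\mu(x')\,d\gamma(x)\,d\tau,\\
\rho(s)=\inf\{r>0:\mathcal D(s,r)\ge(m^2-1)\theta\}.
\end{gather*}
\end{defses}

\begin{lemma}\label{lem:density}
For every blowup sequence and all positive $r_j\to0$,
\begin{equation}\label{eq:density}
\mathcal D(s_j,r_j)=\int_0^1\int_\Sigma\sum_{a,b=1}^m\Big(1-\frac{(u_b-u_a)^2}{r_j^2}\Big)_+^2d\gamma\,ds+o(1).
\end{equation}
Moreover, $\rho(s)\to0$ as $s\to\infty$, and for large $s$ we have
\begin{equation}\label{eq:rho}
\rho(s)>0,\qquad\mathcal D(s,\rho(s))=(m^2-1)\theta .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:basic}a), the integral of $r^{-2}(1-|x-x'|^2/r^2)_+$ in either variable is uniformly bounded. Take smooth domains $K'\Subset K$ and $I=(0,1)$. Restricting $x$ to the part of $\Gamma$ over $K'$ causes an error of at most $C\gamma(\Sigma\setminus K')+o(1)$. By Proposition \ref{prop:sheets}b), restricting both $x$ and $x'$ to lie over $G_j$ causes a further error $o(1)$. We may then write
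\[
x=y+u_a(y)n(y),\qquad x'=y'+u_b(y')n(y'),\qquad y'=\exp_y(r_j\xi),\quad|\xi|\le2,
\]
with $d\gamma(x)=(1+o(1))\,d\gamma(y)$ and $d\mu(x')=(1+o(1))\,r_j^2\,d\xi$.

The geodesic flow preserves the measure $d\mu(y)\,d\xi$. Hence the triples $(y,\xi,s)$ for which $(y,s)$ or $(y',s)$ lies outside $G_j$ have measure $o(1)$. If $(y,s)\in G_j$ and the geodesic from $y$ to $y'$ leaves $\{\zeta(\cdot,s)>0\}$, then
\[
2r_j\int_0^1|\nabla\zeta|\big(\exp_y(\lambda r_j\xi),s\big)\,d\lambda\ge1 .
\]
Such triples have measure at most $Cr_j\|\nabla\zeta\|_{L^1}=o(1)$. For all remaining triples the geodesic lies in $U_j$, so $|u_b(y')-u_b(y)|\le2\e_jr_j$ and
\[
x'-x=r_j\xi+(u_b-u_a)(y)\,n(y)+o(r_j)
\]
uniformly. Since $\frac2\pi\int_{\R^2}(1-\alpha^2-|\xi|^2)_+d\xi=(1-\alpha^2)_+^2$, we obtain \eqref{eq:density} by letting $K'$ exhaust $\Sigma$.

If $r_j\to0$ so slowly that $u_a/r_j\to0$ locally in measure, then \eqref{eq:density} gives $\mathcal D(s_j,r_j)\to m^2\theta$, and so $\rho(s_j)\le r_j$ for large $j$. Every sequence tending to infinity contains a blowup sequence, so $\rho(s)\to0$. Finally, the $N_\tau$ are smooth and embedded, so
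\[
\lim_{r\to0}\mathcal D(s,r)=\int_s^{s+1}\gamma(N_\tau)\,d\tau .
\]
As $s\to\infty$ this tends to $m\theta<(m^2-1)\theta$. Continuity of $\mathcal D$ in $r$ gives \eqref{eq:rho}.
\end{proof}

\begin{lemma}\label{lem:thin}
Let $s_j$ be a blowup sequence. Suppose that $r_j\to0$, that $\kappa(s_j)/r_j\to0$, and that $\rho(s)\le2r_j$ for all $s\ge s_j$. Then $(u_m-u_1)/r_j\to0$ locally in measure on $\Sigma\times(0,\infty)$.
\end{lemma}

\begin{proof}
Suppose not. The difference $u_m-u_1$ is at most the sum of $u_b-u_a$ over the admissible pairs. So for one such pair, along a subsequence, Proposition \ref{prop:kpp} gives a nonzero limit $v$.

Fix $l>0$ and apply \eqref{eq:density} to the times $s_j+l$ and the radii $\rho(s_j+l)\le2r_j$. Each of the $m^2$ terms is at most one. The terms $(a,b)$ and $(b,a)$ vanish unless $v_j\le\frac23$, so each of these two is at most $3(1-v_j)$. With \eqref{eq:rho} we obtain
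\[
(m^2-1)\theta\le(m^2-2)\theta+6\int_l^{l+1}\int_\Sigma(1-v)\,d\gamma\,ds .
\]
For large $l$ this contradicts Lemma \ref{lem:spread}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:double}]
By Proposition \ref{prop:tangent} and Corollary \ref{cor:const}, only the bound $m\le2$ is missing from Theorem \ref{thm:main}. Let $m\ge2$. We claim that there is a $C_0$ such that
\begin{equation}\label{eq:key}
\rho(s)\le C_0\,\kappa(s)\qquad\text{for all large }s .
\end{equation}
Otherwise there are $s_j'\to\infty$ with $\kappa(s_j')/\rho(s_j')\to0$. Choose $s_j\ge s_j'$ such that
\[
r_j:=\rho(s_j)\ge\tfrac12\sup_{s\ge s_j'}\rho(s),
\]
and pass to a blowup subsequence. As $\kappa$ is nonincreasing, Lemma \ref{lem:thin} applies. Then \eqref{eq:density} gives $\mathcal D(s_j,\rho(s_j))\to m^2\theta$, contradicting \eqref{eq:rho}. This proves \eqref{eq:key}.

Since $\rho>0$, we conclude that $\kappa(s)>0$ for all large $s$. This excludes $m\ge3$, where $\kappa\equiv0$, and proves Theorem \ref{thm:main}. For $m=2$ it proves Theorem \ref{thm:double}a).

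Suppose that Theorem \ref{thm:double}b) fails for some $\e$. Then we can choose $s_j\to\infty$ such that the estimate fails at $s_j$ with $C=j$, and such that $r_j=j\kappa(s_j)\to0$. By \eqref{eq:key}, Lemma \ref{lem:thin} applies to a blowup subsequence, so $(u_2-u_1)/r_j\to0$ locally in measure. The two points of a fibre over $G_j$ have almost opposite normals, so $d\le u_2-u_1$ at both of them. By Proposition \ref{prop:sheets}b) and the uniform decay of the Gaussian tails,
\[
\int_{s_j}^{s_j+1}\gamma\big(\{x\in N_\tau:d(x,\tau)>r_j\}\big)\,d\tau\to0 ,
\]
which contradicts the choice of $s_j$.
\end{proof}

\begin{remark}
The dimension enters through Lemma \ref{lem:basic}c), Theorem \ref{thm:cpt} and Lemma \ref{lem:gauss}, and we make no claim in higher dimensions. Our results also do not cover the immersed continuation of a flow after it has crossed itself. We leave open whether $\Sigma$ is unique, and whether all six models in Corollary \ref{cor:models}a) occur for a connected surface.
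\end{remark}

\appendix
\section{The collapsing shell: An example with multiplicity two}\label{app}

A smooth self-contact as in \cite{MS} has a double plane as its tangent flow. The following example shows that multiplicity two also occurs where the curvature blows up, even at the type I rate and with $\ov H$ bounded.

\begin{example}
Let $\Omega_t$ have two components. The first is the ball $B_R(0)$ with six cavities of radius $\varrho$, centred at the points $\pm2e_i$. Its purpose is to make $\ov H$ negative. The second is a shell $\{a<|x-x_0|<b\}$, where $|x_0|=10$. VPMCF reduces to
\begin{gather*}
R'=\ov H-\frac2R,\qquad\varrho'=-\ov H-\frac2\varrho,\qquad b'=\ov H-\frac2b,\qquad a'=-\ov H-\frac2a,\\
\ov H=\frac{2(R-6\varrho+b-a)}{R^2+6\varrho^2+a^2+b^2}.
\end{gather*}
We take $R(0)=4$, $\varrho(0)=1$, $b(0)=\delta$ and $a(0)\in(0,\delta]$, and we solve this system until $\min(a,b)$ reaches zero, without imposing $a<b$. For small $\delta$, both $(a^2)'$ and $(b^2)'$ lie in $[-5,-3]$, so the lifespan is at most $\delta^2/3$. During this time $R$ and $\varrho$ stay close to their initial values, and $\ov H$ stays close to $-\frac2{11}$.

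Let $\mathcal I_1$ be the set of values $a(0)$ for which $5a^2<3b^2$ at some time. Let $\mathcal I_2$ be the set of those for which $a>b$ at some time. Both are open in $(0,\delta]$. Each condition persists once it holds, because $(5a^2-3b^2)'\le0$ and
\begin{equation}\label{eq:shell}
(b-a)'=2\ov H+\frac2{ab}(b-a).
\end{equation}
So the two sets are disjoint. Small values lie in $\mathcal I_1$, and $\delta\in\mathcal I_2$ by \eqref{eq:shell}. As $(0,\delta]$ is connected, some value lies in neither.

For this value, $\sqrt{3/5}\,b\le a<b$ at all times. The flow is therefore embedded until a time $T$ at which $a$ and $b$ vanish together. Since $(a^2)'$ and $(b^2)'$ tend to $-4$, both radii are $(2+o(1))\sqrt{T-t}$. The singularity is of type I, and its tangent flow is the shrinking sphere with multiplicity two. Solving \eqref{eq:shell} backwards from $T$ gives
\[
(b-a)(t)=-2\int_t^T\ov H(t')\exp\Big(-\int_t^{t'}\frac2{ab}\Big)dt'=\Big(\frac43|\ov H(T)|+o(1)\Big)(T-t),
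\]
so the rate in Remark \ref{rem:rate} is attained.
\end{example}

\end{document}
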